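# Densest planar packings with finitely many sizes of discs need not be periodic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finite set of radii for which no densest packing of the plane by discs is invariant under a nonzero translation. More generally, every set of Wang tiles can be coded by a finite set of algebraic radii. It follows that no algorithm decides whether discs of given sizes can be packed with a given density. The proof does not use a computer.

## 1. Introduction

Fix a finite set $R$ of positive numbers, and pack the plane with discs whose radii belong to $R$, in any proportions. Let $\delta(R)$ be the largest possible density. Is it always attained by a periodic packing?

For one radius the answer is yes, by the theorem of Thue and L. Fejes Tóth (see [FT]). The same packing is optimal when the radii are close to each other [Bl]. A packing is *compact* if each hole is bounded by three mutually tangent discs. Nine ratios of two radii admit compact packings, and for each of them a periodic compact packing is densest. This is due to Heppes [He], Kennedy [K], and Bédaride and Fernique [BF]. Fernique, Hashemi and Sizova [FHS] found the 164 triples of radii that admit compact packings. Fernique and Pchelina [FP] determined $\delta(R)$ for 31 of them, and again a periodic packing attains it.

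One stated goal of [FHS] was to find a densest aperiodic packing, as a simple model of a quasicrystal. The authors asked whether more sizes would give one. Fernique [F] conjectured that aperiodic sets of discs exist, and asked whether the corresponding decision problem is solvable.

In this paper we show that there is a finite set $R$ all of whose densest packings are nonperiodic, and that the equation $\delta(R)=\delta$ is undecidable. The questions in [FHS] and [F] are phrased for compact packings. Our packings have holes bounded by four discs, so those versions remain open, but our packings are densest among all packings. We do not estimate the number of radii needed.

The upper bound uses Kennedy's localizing potentials [K], which are related to Heppes' cell balancing. The aperiodicity comes from Wang tiles [Be], as in Radin's lattice models with nonperiodic ground states [Ra]. Discs have no edges on which to put matching rules, so the rules must be carried by the radii. We find a packing whose radii can be changed locally at no cost in density to first order, provided that neighboring radii satisfy two relations. We then choose the radii so that these relations are the matching rules. Deformations that open some contacts while radii vary go back to [FT] and are studied in [CG] and [CZ].

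Section 2 states the theorem and describes the method. Section 3 proves that a certain packing with three sizes of discs is densest, with a penalty for each departure from it. Sections 4 and 5 extend this to perturbed radii. Section 6 constructs the radii, and Section 7 completes the proof. The calculations are in three appendices.

## 2. Localizing potentials

The density of a packing is the upper limit, as $n\to\infty$, of the covered fraction of $[-n,n]^2$. A set of Wang tiles is a finite set of unit squares with colored sides. In a tiling, translates of them are placed on $\mathbb Z^2$ so that adjacent sides have the same color. Berger [Be] proved that the existence of a tiling is undecidable. He also proved that there are *aperiodic* sets, which admit tilings but none with a nonzero period.

**Theorem.** *There is an algorithm which, given a set $\mathcal T$ of Wang tiles, produces a finite set $R\subset[\frac14,1]$ of algebraic numbers and a number $\delta$, with $\delta/\pi$ algebraic, such that:*

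1. *$\delta(R)\le\delta$, with equality if and only if $\mathcal T$ tiles the plane.*
2. *If $\mathcal T$ is aperiodic, there are packings with radii in $R$ and density $\delta$, and none of them is invariant under a nonzero translation.*

For upper bounds we may assume that the packing is saturated. We use the triangulation of the centers that is dual to the power diagram. Its edge lengths and vertex degrees are bounded. Distances in a packing are counted in edges of this triangulation, so a ball of radius $j$ contains $O(j^2)$ triangles. The *gap* of an edge is its length minus the radii at its ends.

If a triangle $T$ has area $A(T)$, angles $\theta_i$ and radii $r_i$, its *excess* is
$$E(T)=\delta A(T)-\tfrac12\sum_i r_i^2\theta_i .$$
Sums and counts are taken over $[-n,n]^2$, and $\gtrsim$ denotes an inequality with an error $O(n)$. Up to such an error, $\sum E(T)$ is $4n^2\delta$ minus the covered area.

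A localizing potential is a function of the triangles whose sum is nonnegative for local reasons. One subtracts it from $E$ and bounds the difference locally. We need more than $\sum E\gtrsim0$. We will show that $\sum E$ is at least a constant times the number of places where the packing fails to code a tiling.

The letters $C$ and $\kappa$ denote large and small positive constants. They may change from line to line, and they never depend on $\mathcal T$.

## 3. The potential for three sizes of discs

Let
$$a=1,\qquad b=2\sqrt3-3,\qquad c=2-\sqrt3,\qquad m=b+c,\qquad L=a+c=\sqrt3\,m .$$
Take a triangular lattice of side $2L$. Put a *large* disc of radius $a$ at each vertex, a *medium* disc of radius $b$ at the center of each face, and a *small* disc of radius $c$ at the midpoint of each edge. This is the classical packing $P_0$ by the incircles of the Archimedean tiling $(4,6,12)$. All its triangles have angles $30^\circ,60^\circ,90^\circ$, and its density is
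$$\delta_0=\frac{\pi(1+2b^2+3c^2)}{6Lm}=0.9286038\ldots$$

In this section the radii are $a,b,c$, and $\delta=\delta_0$. Fix a small $\tau>0$. A small disc is *regular* if its ring of neighbors is $abab$ and all gaps in its four triangles are at most $\tau$. The triangles at regular discs are *good*, and all others are *bad*.

**Lemma 1.** *There is $\kappa_\tau>0$ such that $\sum_{T\text{ bad}}E(T)\gtrsim\kappa_\tau N_{\rm bad}$, where $N_{\rm bad}$ is the number of bad triangles.*

The proof uses saturation only through the bounds on edge lengths and degrees. Call an edge of length $l$ *long* if $l^2\ge s^2+2cs$, where $s$ is the sum of the radii at its ends. A triangle is long if it has a long edge. All other edges and triangles are *short*.

### 3.1 Long triangles

We adapt an argument of Rogers [Ro]. Let $o$ be the point from which the tangents to the three discs of $T$ have a common length $\rho$. Let $h$ be the signed distance from $o$ to an edge, positive on the side of $T$. For the two triangles on an edge, $h+h'$ is the length of the dual edge, so it is nonnegative. For a short edge, $h>0$ by Appendix A.

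Let $d\ge r$ be the distance along the edge from an endpoint of radius $r$ to the foot of $o$. Put
$$u=\arctan(h/d),\qquad u_0=\arctan(\rho/r),\qquad M=\frac{r\rho}{2u_0},\qquad x=\tfrac12dh-uM .$$
Then $|u|\le u_0$, and the angle at a vertex is the sum of its two values of $u$. Hence
$$E(T)=\tilde E(T)+\delta_0\sum x,\qquad \tilde E(T)=\sum_i\theta_i\left(\delta_0M_i-\tfrac12r_i^2\right),$$
where the first sum is over the six ends of edges.

For a fixed edge, $x$ is odd in $h$. It is also nondecreasing. Indeed, $M$ is an increasing function of $y=d\sec u=r\sec u_0$, and
$$dx/du=\tfrac12y^2-M-yM'(y)\,u\tan u .$$
When $d=r$ we have $x\equiv0$, so the right side vanishes when $u$ is replaced by $u_0$. It is therefore nonnegative for $|u|\le u_0$.

So the terms $x$ are nonnegative on a short edge, and have a nonnegative sum over the two sides of a long edge. We may therefore replace $E$ by $\tilde E$ on all long triangles.

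Appendix B shows that $\tilde E\ge0.009$ for every long triangle. We divide $\tilde E$ equally among the small discs of the triangle, if there are any. By the same appendix, each share is at least $0.0053$. If the edge opposite the disc is long, the share is at least $0.0092$, except in a triangle $ccc$, where it is at least $0.0068$. If the triangle has only one small disc, the share is at least $0.014$.

### 3.2 Short triangles

A star will refer to the *tight* triangle, with the same radii and no gaps. Open only the edge $e$ of the tight triangle, to its length in $T$. Let $\vartheta_e$ be the resulting increase of the opposite angle, and $f_e$ the increase of the excess. Appendix A shows that
$$E(T)\ge E^*+\sum_ef_e,\qquad f_e\ge0.0266\,\vartheta_e . \tag{1}$$
At a small disc with incident edges $e,e'$ and opposite edge $e''$, it also gives
$$-\beta_e\vartheta_e-\beta_{e'}\vartheta_{e'}\le\theta-\theta^*\le\vartheta_{e''} . \tag{2}$$
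Here $\beta_e=\frac12$ for an edge $cc$. For an edge $ac$ it is $1.25$ in a triangle $aac$ and $0.92$ in a triangle $acc$. In all other cases it is $1$.

A tight triangle without a small disc has $E^*>0.007$. In the other short triangles we divide $E^*$ equally among the small discs, and distribute each $f_e$ as follows.

- If $e$ has no small endpoint, the opposite disc gets $f_e$.
- Otherwise the opposite disc, if it is small, gets $0.0096\,\vartheta_e$. The small endpoints share the rest equally.

Name a corner at a small disc by its two neighbors. The tight angles, and lower bounds for the shares of $E^*$ in units of $10^{-3}$, are:

| corner | $aa$ | $ab$ | $ac$ | $bb$ | $bc$ | $cc$ |
|---|---|---|---|---|---|---|
| $\theta^*$ (degrees) | 104.12 | 90 | 77.80 | 78.69 | 68.53 | 60 |
| share | −3.493 | 0 | −1.029 | 4.25 | 1.459 | 0.899 |

By (1) and (2), in the same units, a corner gets at least a further $0.296$ for each degree by which $\theta<\theta^*$. It gets at least $0.167$ for each degree by which $\theta>\theta^*$, and this improves to $0.46$ for a corner $aa$.

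### 3.3 The sum around a small disc

To prove Lemma 1 we show that each small disc which is not regular receives a total bounded below by a positive constant.

Suppose first that all its triangles are short. Let $S$ be the sum of the tabulated shares, and let $X=\sum\theta^*-360$. The total is at least $S+0.296X$, and at least $S-0.167X$. Since $S\ge-0.0336(360+X)$, we may assume $X<47$. Rings with no $a$, the ring $aabb$, and rings of length at least five with just one $a$ have $S>0$. The following table settles all but two of the others.

| ring | $X$ | $S\ge$ |
|---|---|---|
| $aaa$ (rate $0.46$) | $\le-47$ | −10.5 |
| other rings of length 3 | $\le-75$ | −5.6 |
| length 4, one $a$ | $\le-22$ | −0.3 |
| $aaab$ | $\ge28$ | −7 |
| $aabc$ | $\le-19.5$ | −3.07 |
| $aacc$ or $acac$ | $\le-40$ | −4.7 |
| $abac$ | $\le-24$ | −2.1 |
| length $\ge5$, two $a$'s, adjacent | $\ge19$ | −3.8 |
| length $\ge5$, two $a$'s, not adjacent | $\ge11.19$ | −3.22 |

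The two remaining rings are $abab$ and $aaac$. For $abab$ the total is at least $0.0266\sum\vartheta_e$, which is bounded below if some gap exceeds $\tau$.

For $aaac$ the shares of $E^*$ add up to more than $-0.00905$, and $X$ exceeds $0.0671$ radians. For an edge at the disc, let $\Lambda$ be the sum of $\beta_e\vartheta_e$ over its two triangles. By (2), the four values of $\Lambda$ add up to at least $0.0671$. Appendix B shows that each edge gives the disc at least $0.14\min(\Lambda,0.07)$. So the total is at least $0.00939-0.00905>0$.

Now suppose that the disc has a long triangle, and use units of $10^{-3}$ again. If its short triangles include $p$ corners $aa$ and $q$ corners $ac$, they contribute at least
$$-3.493p-1.029q+0.296\max(0,\,104.1p+77.8q-360).$$
This is at least $-10.48$, and at least $-8.1$ unless $(p,q)=(3,0)$. So two long triangles suffice. If there is only one, its long edge is opposite the disc. Note that a ring containing both $a$ and $c$ has at least two corners of type $ab$ or $ac$.

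- If the long triangle is $ccc$, its angle at the disc is at least $60^\circ$. For $p\le1$ the short triangles contribute more than $-6.6$, against its share of $6.8$. For $p\ge2$ their tight angles exceed their actual angles by more than $63^\circ$ in total, and their contribution is positive.
- Otherwise only $(p,q)=(3,0)$ needs attention, and only when the long triangle has a second small disc. Then there is also a short corner $ab$. The tight angles of the short corners add up to more than $402^\circ$, and again their contribution is positive.

This proves Lemma 1.

## 4. Local inequalities for perturbed radii

Let $\varepsilon>0$ be small. Put large discs on a triangular lattice of side $\sqrt3(1+b+\varepsilon)$. Each upward lattice triangle holds a *plus* disc of radius $b_+=b+\varepsilon$, touching its three large discs. Near the midpoint of each edge put the small disc that touches the two large discs and the plus disc. In each downward lattice triangle put the *minus* disc that touches the three small discs. Call this packing $P_1$ and its density $\delta_1$.

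Up to $O(\varepsilon^2)$, the small radius is $c_1=c+\frac{\sqrt3}2\varepsilon$ and the minus radius is $b_-=b-\sqrt3\varepsilon$. The small centers lie $\frac{1+\sqrt3}2\varepsilon$ off the lattice edges. The gap between a minus disc and a large disc is $(1+\sqrt3)\varepsilon$.

In this section and the next, $0<\eta\le\varepsilon^2$ and $|\delta-\delta_1|\le\eta$. The set $R$ consists of $1$, $b_-$, and finitely many numbers within $\eta$ of $b_+$ or $c_1$. Until they are fixed in Section 5, $\tau$ and $\varepsilon$ do not affect the constants $C$ and $\kappa$.

Given a saturated packing with radii in $R$, shrink its discs about their centers to $1-C\varepsilon$ times $a$, $b$ or $c$. We use the triangulation and the good triangles of the shrunken packing, but compute excesses and gaps with the true radii. This changes each excess by $O(\varepsilon)$, so Lemma 1 still holds for small $\varepsilon$. A large or medium disc whose triangles are all good has 12 or 6 of them, respectively.

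For a good triangle $T$, let $\gamma(T)$ be the sum of its gaps, omitting a gap between a large disc and a minus disc. Let $\Gamma(T)$ be the sum of $\gamma$ over the good triangles within distance 3 of $T$. We need three inequalities, of increasing accuracy. The first follows from (1):
$$E(T)\ge\kappa\gamma(T)-C\varepsilon . \tag{3}$$

### 4.1 The first vertex potential

Near the triangle of $P_0$ we use as coordinates the angles $\theta_a,\theta_b$, the gaps $g_{ac},g_{bc}$ and the small radius. Keep the angles fixed, scale the triangle by $1+t$, and change the radii by $db$ and $dc$. To first order,
$$g_{ac}=Lt-dc,\qquad g_{bc}=mt-db-dc,\qquad dE=\tfrac\pi6\left[(1+2b^2+3c^2)t-2b\,db-3c\,dc\right].$$
So for some constants $\nu_a,\nu_b$, the differential of $E$ at $P_0$, with $\delta=\delta_0$, is
$$dE=\omega_1g_{ac}+\omega_2g_{bc}+\mu\,dc+\nu_a\,d\theta_a+\nu_b\,d\theta_b, \tag{4}$$
$$\omega_1=\tfrac\pi6\left(10-\tfrac{16}{\sqrt3}\right),\qquad\omega_2=\tfrac\pi6\left(4\sqrt3-6\right),\qquad\mu=\tfrac\pi6\left(\tfrac5{\sqrt3}-2\right).$$
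These three numbers are positive. So is $\omega_2-\mu=\frac\pi6(7/\sqrt3-4)$.

Summing (4) over a period of $P_1$ shows that $\mu(c_1-c)+(\delta_1-\delta_0)Lm/2=O(\varepsilon^2)$. Also, $\theta_a$ has a negative derivative with respect to $g_{ab}$. So if all twelve triangles at a large disc are good, the angle sum there gives
$$g_{ab}\le C(\varepsilon+\Gamma(T)). \tag{5}$$
Finally, if $T$ has a plus disc, then $\theta_b-\pi/3$ is a positive multiple of $2g_{ac}/\sqrt3-g_{ab}$, up to $O(\varepsilon^2)$ and terms quadratic in the gaps.

Put $U_1=\nu_a(\theta_a-\frac\pi6)+\nu_b^\pm(\theta_b-\frac\pi3)$, where $\nu_b^-=\nu_b$ is used at minus discs and a slightly larger constant $\nu_b^+$ at plus discs. Taylor's formula and (5) show that, if there is no bad triangle within distance 3,
$$E(T)-U_1(T)\ge\kappa\gamma(T)-C\tau\Gamma(T)-C\varepsilon^2 . \tag{6}$$

### 4.2 The second vertex potential

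A regular disc is a *mismatch* if its two medium neighbors are both plus or both minus. Suppose that a minus disc has only good triangles and that none of its small neighbors is a mismatch. The twelve triangles at these three small discs form a *cell* $H$. This is a hexagon whose vertices are three large and three plus centers. Let $\phi_1,\phi_2,\phi_3$ be its angles at the plus centers, and let $\gamma(H)=\sum_{T\subset H}\gamma(T)$.

Let $r$ be the list of the three plus radii and three small radii of $H$. Let $g$ be the list of the 18 gaps counted by $\gamma(H)$. These data determine the cell analytically, including the radius $G(r,g)$ of its central disc. They first determine the three pairs of triangles at the plus discs, hence the triangle of large centers, hence the small centers, and finally the central disc. In an actual cell $G=b_-$. For all $(r,g)$ near their values in $P_1$, put
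$$F(r,g)=\sum_{T\subset H}E(T)-\nu\sum_i\left(\phi_i-\tfrac{2\pi}3\right)-\nu'(G-b_-).$$

At $\varepsilon=0$, consider variations that have the full symmetry of the cell and fix $\phi_i$ and $G$. The hexagon stays regular, so its side equals its circumradius. With signs marking gaps at the plus and minus discs, this says
$$g_{ab}^+=g_{bc}^++g_{bc}^-+2\,dc .$$
The angle terms of (4) cancel in the sum over the cell, and we obtain
$$dF=6\left[2\omega_1g_{ac}+(\omega_2-\mu)(g_{bc}^++g_{bc}^-)+\mu g_{ab}^+\right]. \tag{7}$$
Such a variation is zero if it has no gaps. So the derivative of $(\phi_i,G)$ with respect to the common plus radius and the common small radius is invertible.

For $\delta=\delta_1$ there are therefore unique $\nu,\nu'$, continuous in $\varepsilon$, with $\partial F/\partial r=0$ at $P_1$. By (7), symmetry and continuity, all the derivatives $\partial F/\partial g$ are at least $\kappa$ near $P_1$.

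Put $W(r)=F(r,0)$. Let $U_2=\nu(\theta_b-\frac\pi3)$ on triangles with a plus disc, and $U_2=0$ on the others. For every cell,
$$\sum_{T\subset H}(E-U_2)\ge W(r)+\kappa\gamma(H),\qquad |W(r)|\le C(\eta^2+|\delta-\delta_1|). \tag{8}$$

When the gaps counted by $\gamma$ vanish, the radii satisfy two relations. In a cell,
$$\Psi:=G(r,0)-b_-=0 .$$
At a plus disc whose triangles are all good,
$$\Phi:=\sin 2(\theta_1+\theta_2+\theta_3)=0 .$$
Here $\theta_i$ is the angle at the plus disc in the tight triangle formed with a large disc and its $i$th small neighbor. In general $|\Phi|$ and $|\Psi|$ are at most $C$ times the sum of $\gamma$ nearby.

Fix $0<\sigma\le\eta$. A *fault* is a place where $|\Phi|\ge\sigma$ or $|\Psi|\ge\sigma$. A *defect* is a bad triangle, a mismatch or a fault.

## 5. The global inequality

**Lemma 2.** *If $\tau$, and then $\varepsilon$, are small enough, the number $N_{\rm def}$ of defects satisfies*
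$$\sum_TE(T)\gtrsim\kappa\sigma N_{\rm def}+\sum_{\rm cells}W .$$

We first bound the number of mismatches:
$$C\left(\varepsilon N_{\rm bad}+\sum\gamma\right)\gtrsim\varepsilon N_{\rm mis}. \tag{9}$$
Suppose that within distance $J_0$ of a mismatch there is no bad triangle and $\sum\gamma\le\kappa'\varepsilon$. It suffices to reach a contradiction for $J_0$ large and then $\kappa'$ and $\varepsilon$ small. Let $\approx$ denote equality up to $C(\kappa'\varepsilon+\varepsilon^2)$.

For an edge $bc$, let $\pi+Y$ be the sum of the two angles next to it at the small center. The two such edges at a small disc have opposite values of $Y$, and $|Y|\le C\varepsilon$ by (5). At a plus disc $Y\approx-y$, where $-y\le-\kappa\varepsilon$ is the value in $P_1$. So every mismatch in the ball lies between two minus discs.

In a triangle with a minus disc, the two sides at the small center have their lengths in $P_1$, up to $\approx$. So the deviations of $\theta_b$ and $\theta_c$ from their values in $P_1$ are proportional, up to $\approx$. The angle sum at the minus disc then gives $\sum Y\approx3y$ over its three edges $bc$. An edge that does not lead to a mismatch has $Y\approx y$. So if $k$ of the edges lead to mismatches, their sum is $\approx ky$.

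Let $N_j\ge1$ count the mismatches next to a minus disc within distance $j$ of the given mismatch. Sum the last relation over these minus discs. Interior terms cancel, and the errors total at most $y/2$. Hence $\frac12yN_j\le C\varepsilon(N_j-N_{j-2})$. So $N_j$ grows exponentially, which contradicts $N_j\le Cj^2$ for large $J_0$. This proves (9).

Now we interpolate between the potentials. Let $\zeta_1$ be $0$ at vertices within distance $J$ of a bad triangle, $1$ at distance $2J$ or more, and linear in the distance in between. Define $\zeta_2\le\zeta_1$ in the same way, using both bad triangles and mismatches. Subtract from $E$ the potential $\zeta_1U_1+\zeta_2(U_2-U_1)$, where each angle term is multiplied by the cutoff at its own vertex. Its sum around every vertex is zero.

Group the good triangles into cells and single triangles. On the latter $\zeta_2=0$. If the cutoffs were constant on a group, we could apply (3), (6) and (8) with weights $1-\zeta_1$, $\zeta_1-\zeta_2$ and $\zeta_2$.

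The variation of $\zeta_1$ causes an error of at most $C(\varepsilon+\Gamma)/J$ per triangle, by (5). The variation of $\zeta_2$ causes an error of at most $C(\eta+\gamma(H))/J$ per cell, because the angles of the hexagon are within $C(\eta+\gamma(H))$ of $2\pi/3$. These errors occur only where the cutoffs vary. Therefore
$$\sum_{T\text{ good}}E\gtrsim\left(\kappa-C\tau-\frac CJ\right)\sum\gamma+\sum_{\rm cells}W-CJ^2\left(\varepsilon N_{\rm bad}+\varepsilon^2N_{\rm mis}\right).$$
Choose $\tau$ and $J$ so that the first coefficient is positive. For small $\varepsilon$, Lemma 1 and (9) absorb the last term. What remains besides $\sum W$ is at least $\kappa(N_{\rm bad}+\sum\gamma)$. Mismatches are bounded by (9), and near a fault the sum of $\gamma$ is at least $\kappa\sigma$. This proves Lemma 2.

We now fix a rational $\varepsilon$, small enough for Lemma 2 and for the continuity arguments below.

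## 6. Coding tiles by radii

Move the large centers of $P_1$ so that the lattice edges change length slightly. Each upward lattice triangle determines a plus disc and three small discs by the same tangencies as in $P_1$, and these satisfy $\Phi=0$. Call the configuration a *solution* if $\Psi=0$ in every cell. A solution whose radii are within $\varepsilon^2$ of those of $P_1$ is a packing. We regard $\Psi$ and $W$ as functions of the six large centers on which they depend. In this section $W$ is computed with $\delta_1$.

### 6.1 Modes

Let $n_1,n_2,n_3$ be the vectors from the center of an upward triangle to its vertices. Suppose that a displacement $u$ extends its sides by $\ell_1,\ell_2,\ell_3$, with sum $S$. By symmetry and Appendix C, the following hold to first order.

- The change $db$ of the plus radius is a positive multiple of $S$.
- The changes of the small radii are $dc_j=(\frac12+O(\varepsilon))\ell_j+O(\varepsilon)S$.
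- The relation $\Phi=0$ says that $db$ is a fixed positive multiple of $dc_1+dc_2+dc_3$.
- The relation $\Psi=0$ says that the numbers $w=S-(\xi+1)\ell_j$ on the three sides of a downward triangle add up to zero. Here $\xi=2+3\sqrt3+O(\varepsilon)$, and $w$ is a fixed combination of $db$ and $dc_j$.

So, up to a constant factor, the linear part of $\Psi$ in the cell centered at $z$ is
$$Ku(z)=\sum_jn_j\cdot\left[u(z+2n_j)+\xi u(z-n_j)\right].$$

The *mode* at the center $p$ of an upward triangle is the displacement
$$u(p+n_j)=\xi n_j^\perp,\qquad u(p-2n_j)=n_j^\perp,$$
with $u=0$ elsewhere. It satisfies $Ku=0$, because $n_j\cdot n_k^\perp$ is antisymmetric in $j$ and $k$. We write $u_h$ for the sum of the modes with amplitudes $h(p)$.

A mode strains nine upward triangles. Six are the nearest neighbors of $p$, which we call *lateral*. Their extensions are proportional to $(2,\xi,2\xi+1)$. The other three are the *tips*, centered at $p-3n_j$, with extensions proportional to $(1,-1,0)$. Say that a disc *feels* the mode if its radius changes to first order. These discs are the four in each lateral triangle and two small discs in each tip.

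**(M)** *Keep the first-order radius changes of a mode on a subset of the discs that feel it, and set the others to zero. If the linearized relations still hold, the subset is empty or consists of all these discs.*

In a lateral triangle the $dc_j$ have the same sign, and in a tip two of them are opposite. So by $\Phi$ each of the nine triangles is kept or dropped as a whole. Next, $w\ne0$ on all sides of a lateral triangle and on the two strained sides of a tip. Two consecutive lateral triangles border a downward triangle whose third neighbor is unstrained. So do a tip and a lateral triangle that share a vertex. Thus $\Psi$ links all nine triangles, which proves (M).

A *region* is a large triangle $\Omega$ of lattice points with its corners in the directions $-n_j$. Its modes are those supported in it. A disc feels $\Omega$ if it feels one of these modes.

**(R)** *Two solutions that agree outside $\Omega$ give the same radius to every disc that does not feel $\Omega$.*

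Every upward triangle meeting $\Omega$ is lateral for some mode of $\Omega$, except for the three tips at its corners. Consider the cell across the side of such a tip opposite the corner. Its equation $\Psi=0$ involves $\Omega$ only through the plus radius of the tip, and determines that radius. The radius of the small disc on that side is then determined as well. This proves (R).

### 6.2 Exact modifications

Write the points of $\Omega$ as $z_0-\sum\alpha_jn_j$ with $\alpha_j\ge0$ and $\sum\alpha_j=N$, and identify them with the monomials $X^\alpha$. The cells that involve $\Omega$ correspond in the same way to the monomials of degree $N+2$. Put $u_j=n_j\cdot u$, so that $\sum u_j=0$. Then
$$Ku=\sum_jq_ju_j,\qquad q_j=X_j^2+\xi X_{j+1}X_{j+2}.$$
We have $q_1-q_3=(X_1-X_3)(X_1+X_3-\xi X_2)$, and similarly for $q_2-q_3$. These polynomials are coprime. Their common projective zeros are $(1,1,1)$ and the three permutations of $(1,1,\xi-1)$.

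It follows that, on displacements supported in $\Omega$, the kernel of $K$ has dimension $\binom N2$ and is spanned by the modes. The image has codimension $\binom{N+4}2-2\binom{N+2}2+\binom N2=4$. So it is the orthogonal complement of
$$\chi_0=1,\qquad\chi_j=(\xi-1)^{\alpha_j}\quad(j=1,2,3).$$
Up to constant factors, these are four distinct characters of the lattice. For finitely supported $f$, define
$$Q_k(h,f)=\sum_{\rm cells}\chi_k\Psi''(u_h,u_f)\quad(0\le k\le3),\qquad Q_4(h,f)=\sum_{\rm cells}W''(u_h,u_f),$$
where the Hessians are taken at $P_1$.

**Lemma 3.** *Let $z(t)$ be an analytic family of solutions with $z(0)=P_1$ and $z'(0)=u_h$. Let $f$ be supported on the modes of $\Omega$. Suppose that $Q_k(2h+f,f)=0$ for $0\le k\le4$, and that the five functionals $Q_k(h+f,\cdot)$ are independent on these modes. Then there is an analytic family of solutions with derivative $u_{h+f}$ which agrees with $z(t)$ outside $\Omega$. The changes in the areas of its discs add up to zero.*

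*Proof.* Try $\tilde z=z(t)+tu_{f+f'}+t^2v$, with $u_{f'}$ and $v$ supported in $\Omega$. We impose $t^{-2}\Psi(\tilde z)=0$ in each cell, and $t^{-2}\sum(W(\tilde z)-W(z))=0$. These equations are analytic at $t=0$, where they read
$$Kv+\tfrac12\Psi''(u_{2h+f+f'},u_{f+f'})=0,\qquad Q_4(2h+f+f',f+f')=0 .$$
By hypothesis they have a solution with $f'=0$, and there the derivative with respect to $(v,f')$ is onto. So the implicit function theorem applies. The total area of the cells and the angle sums at the plus discs are unchanged. Hence the second equation says that the total area of the discs is unchanged. ∎

### 6.3 The background

Use lattice coordinates in which $(0,0),(1,0),(0,1)$ is an upward triangle. Let $M$ be a large multiple of 10. The *tile regions* and the *check regions* are the translates by $M(i,j)$ of
$$\{x,y\le1.1M,\ x+y\ge1.7M\}\qquad\text{and}\qquad\{x,y\le0.9M,\ x+y\ge0.9M\},$$
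respectively. The check region $(i,j)$ overlaps the tile regions $(i,j)$, $(i-1,j)$ and $(i,j-1)$. All other pairs of regions are at distance at least $\kappa M$.

We choose amplitudes $h_0$, periodic under $M\mathbb Z^2$, with two properties. A *position* is a disc of $P_1$ modulo $M\mathbb Z^2$.

**(B1)** *On the modes of any region, the functionals $Q_k(h_0,\cdot)$ are independent. This remains true after deleting the modes within ten lattice steps of any one point.*

**(B2)** *If the radius changes under $u_{h_0}$ at one plus position and three small positions satisfy the linearized $\Phi$, these are the positions in one upward triangle. If three values of $w$ add up to zero, they belong to the sides of one downward triangle.*

Both hold for generic $h_0$. For (B1) it is enough to find one example. Appendix C shows that $Q_1,Q_2,Q_3$ are nonzero and that $Q_0,Q_4$ are linearly independent. Translating both arguments multiplies $Q_1,Q_2,Q_3$ by distinct nontrivial characters, and fixes $Q_0$ and $Q_4$. So the vectors $(Q_k(h,f))_k$ span $\mathbb R^5$, even if $h$ and $f$ must have finite support outside a given bounded set. Choose five pairs $(h,f)$ with mutually distant supports and independent vectors, and add the five functions $h$. For large $M$ we can put two copies of this pattern in each region, all far apart. This gives (B1).

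For generic $h_0$, a relation as in (B2) holds only if it holds for all periodic $h$. It involves at most four bounded sets of modes. For large $M$ we can cut the torus away from these sets and obtain an identity for all $h$ on the plane.

We test this identity on polynomials. Since $\xi\ne2$, $u_h$ is a nonzero multiple of $\nabla^\perp h$, plus higher derivatives. So on a side perpendicular to $n_j$, both $dc$ and $w$ are nonzero multiples of $D_jh$, plus higher derivatives, where $D_j=\partial_{n_j}\partial_{n_j^\perp}$. The $D_j$ are pairwise coprime and add up to zero.

Quadratic $h$ shows that the three sides in the relation have different directions. Compare them with the sides of the upward triangle of the plus disc, or of any downward triangle in the case of $w$. If they are translated from these by $v_1,v_2,v_3$, then cubic $h$ gives $\sum(v_j\cdot\nabla)D_j=0$. Hence $v_1=v_2=v_3$. In the case of $\Phi$ the common translation is zero, because $db$ is a nonzero functional of finite support. This proves (B2).

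The only common zero of $q_1-q_3$ and $q_2-q_3$ with $|X_1|=|X_2|=|X_3|$ is $(1,1,1)$. By Fourier expansion, $K$ maps the periodic displacements onto the periodic functions of mean zero. It maps a dilation to a nonzero constant. So there is an analytic family of periodic solutions with derivative $u_{h_0}$. We call it the *background*.

### 6.4 The radii

A *state* of a tile region is a tile of $\mathcal T$. A state of a check region is a tile together with a matching western neighbor and a matching southern neighbor.

For each state $s$ we choose amplitudes $f_s$ on the modes of the corresponding region, subject to $Q_k(2h+f_s,f_s)=0$. For a tile, $h=h_0$. For a triple, $h$ is $h_0$ plus the amplitudes of its three tiles, placed in their regions.

By (B1), these equations define near the origin a manifold whose tangent space is given by $Q_k(h_0,f_s)=0$. Consider a nonzero linear form in the $f_s$ that involves only modes near one point. By the second part of (B1), it does not vanish on this tangent space. So we can choose a point of the manifold, as close to the origin as we like, at which any given finite set of such forms is nonzero. We do this for the nonzero forms that arise from a linearized relation at correctly arranged positions, with any states assigned to its discs.

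Apply Lemma 3 to the background for each tile. Then apply it again for each triple, starting from the background modified by the three tiles. By (R), the radius of a plus or small disc depends only on its position and on the states of the regions it feels. We call these data its *label*.

Fix a small $t>0$. Let $R$ consist of $1$, $b_-$ and the radii of all labels. Attach to each plus or small radius in $R$ one label that produces it. Let $\delta$ be the density of the background.

Let $\eta$ bound the deviation from $P_1$ of all radii in the background and its modifications. We may take $\eta$ and $\sigma$ proportional to $t$, with $\sigma/t$ so small that $|\Phi|<\sigma$ or $|\Psi|<\sigma$ implies the corresponding linearized relation among the labels. Given any $C_0$, for small $t$ we then have
$$C_0M^2\eta^2\le\sigma\le\eta\le\varepsilon^2 . \tag{10}$$

**Lemma 4.** *Suppose that a ball of radius $100M$ in a packing with radii in $R$ has no defect. On the concentric ball of radius $50M$, the labels identify the triangulation with a part of $P_1$, modulo $M\mathbb Z^2$. They give each region a single state, and overlapping regions have compatible states.*

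*Proof.* The triangulation is locally that of $P_1$, and the labels satisfy all linearized relations. Since the $f_s$ are small, the contributions of $h_0$ satisfy these relations by themselves. Consider the honeycomb graph whose vertices are the medium discs and whose edges are the small discs. By (B2), the positions map it locally bijectively to the same graph for $P_1$ modulo $M\mathbb Z^2$. The only 6-cycles of the latter are its faces. This gives the identification, possibly with a reflection.

By the choice of the $f_s$, the coefficient of each variable $f_s(p)$ vanishes in each relation. Apply (M) to the discs that feel the mode $p$ and whose labels give its region the state $s$. We find that all discs feeling $p$ agree on the state. Adjacent modes share a lateral triangle, so the region has a single state. Finally, if two regions overlap, some disc feels both, and its label contains compatible states. ∎

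## 7. Proof of the theorem

Compute $W$ with $\delta$ again. Its sum over a period of the background is zero, and it follows from (8), applied with $\delta_1$, that $|\delta-\delta_1|\le C\eta^2$. So Lemma 2 applies, and $|W|\le C\eta^2$ in every cell of every packing.

Consider a cell at distance more than $100M$ from all defects. By Lemma 4, its value of $W$ is the background value at its position plus at most two increments. These come from the modifications in a tile region and in a check region.

Group the background values by periods, and the increments by regions. Every complete group has sum zero, by Lemma 3 in the case of the increments. Apart from boundary effects, the incomplete groups and the remaining cells lie within distance $CM$ of a defect. Hence
$$\sum_{\rm cells}W\gtrsim-CM^2\eta^2N_{\rm def}.$$
Take $C_0$ large in (10), independently of $\mathcal T$. Then Lemma 2 gives
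$$\sum_TE(T)\gtrsim\kappa\sigma N_{\rm def}. \tag{11}$$
In particular, $\delta(R)\le\delta$.

If $\mathcal T$ tiles the plane, give the regions the states prescribed by a tiling. The resulting solution is a packing with radii in $R$. Its density is $\delta$, because the modifications preserve the total area of the discs.

Conversely, Lemma 4 shows that a large ball without defects codes a large correctly tiled square. If $\mathcal T$ does not tile the plane, such squares have bounded size. Then every ball of some fixed radius contains a defect, and (11) gives $\delta(R)<\delta$. This proves part 1.

Suppose that a packing of density $\delta$ has a nonzero period. After replacing the period by a multiple, we can saturate and triangulate the packing invariantly. By (11), it has arbitrarily large balls without defects. The period preserves labels, so it shifts the tiled squares coded by these balls by a nonzero vector of bounded length. By compactness, $\mathcal T$ has a tiling with a nonzero period. This proves part 2.

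It remains to describe the algorithm. For a given $M$, the background, its modifications, $\eta$ and $\sigma$ form a finite list of real numbers. In this section we used only the following properties of the list.

- The configurations are solutions, with radii within $\eta$ of those of $P_1$ and determined by their labels.
- The modifications preserve the sum of the squares of the radii.
- Inequality (10) holds.
- The conclusion of Lemma 4 holds. This is a finite combinatorial condition on which tuples of radii are faults.

These conditions are semialgebraic over $\mathbb Q$, since $\Phi$ and $\Psi$ are algebraic functions. Section 6 shows that they can be met for some $M$. By Tarski's theorem [T] we can test each $M$ in turn and find an algebraic solution. Then $R$ and $\delta/\pi$ are algebraic. ∎

## Appendix A. Formulae

Let the edge $ij$ of a triangle $ijk$ have length $l$. Put $s=r_i+r_j$, $t=r_i-r_j$, $r=r_k$ and
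$$N_\lambda=l_{ik}^2+l_{jk}^2-l^2+\lambda\left[r_i^2+r_j^2-2r^2-st\,(l_{ik}^2-l_{jk}^2)/l^2\right].$$
The signed distance of Section 3.1 is $h=lN_1/(8A)$. The law of cosines gives
$$\frac{\partial\theta_k}{\partial l}=\frac l{2A},\qquad\frac{\partial\theta_i}{\partial l}=-\frac{\cot\theta_j}l,\qquad\frac{\partial E}{\partial l}=\delta_0\tilde h,\qquad\tilde h=\frac{lN_{1/\delta_0}}{8A}.$$
So $\tilde h$ is the signed distance computed with the radii $r_i/\sqrt{\delta_0}$.

Let $1\le\lambda\le1/\delta_0$. Then $N_\lambda$ increases with $l_{ik}$ and $l_{jk}$. When these two edges have no gap,
$$N_\lambda=(s^2+2rs-l^2)(1-\lambda t^2/l^2)+2(\lambda-1)(r_ir_j-r^2). \tag{12}$$
For each of the six kinds of edge, $s(1-\lambda t^2/s^2)\ge2c$. Also $r_ir_j\ge c^2$ and $2c>(\lambda-1)(r+c)$. So a short edge always has
$$N_\lambda\ge\frac{2c}s(s^2+2cs-l^2)>0. \tag{13}$$

We have $\tilde h_{ij}=(\tilde d_{ik}-\tilde d_{ij}\cos\theta_i)/\sin\theta_i$, where $\tilde d$ is the distance from $i$ to the corresponding foot. Hence $\partial\tilde h_{ij}/\partial\theta_i=\tilde h_{ik}/\sin\theta_i$. So on short triangles the mixed derivatives of $E$ with respect to the edge lengths are positive. This gives the first inequality in (1).

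When only one edge is opened, $df_e/d\vartheta=\delta_0N_{1/\delta_0}/4$ and $d(l^2)/d\vartheta=2l_{ik}l_{jk}\sin\theta_k$. Let $\bar\vartheta$ be the value at which the edge becomes long. Up to that point,
$$\cos\theta_k\ge\frac r{r+r_i}+\frac r{r+r_j}-1\ge-\frac1{\sqrt3}.$$
So $\sin\theta_k$ never falls below $0.8$ times an earlier value. Hence $s^2+2cs-l^2\ge1.6\,cs\,(1-\vartheta/\bar\vartheta)$. Integrating (13) gives $f_e\ge0.4\,\delta_0c^2\vartheta\ge0.0266\,\vartheta$.

For (2), let $i$ be small. Shrink its two edges by a common factor until one has no gap. This increases $\theta_i$. The angle opposite the closed edge is acute, since that edge is no longer than $jk$. So closing the other edge also increases $\theta_i$. This gives the upper bound.

For the lower bound, first close $jk$, which decreases $\theta_i$. Since $\partial^2\theta_i/\partial l_{ij}\partial l_{ik}>0$, the two remaining gaps lower $\theta_i$ by at most the sum of their separate effects. For a single gap,
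$$-\frac{d\theta_i}{d\vartheta}=\frac{l^2+l_{jk}^2-l_{ik}^2}{2l^2}\le\frac12+\frac{(r_j-c)(s+2r)}{2s^2}\le\beta_e .$$

## Appendix B. Calculations for three sizes of discs

**Long triangles.** If $ij$ is long, then
$$\rho^2\ge\frac{r^2(2r_ir_j+cs)}{2r(r+s)-cs}. \tag{14}$$
The right side is the value $r^2\tan^2(\theta_k/2)$ of $\rho^2$ when $l^2=s^2+2cs$ and the other edges have no gap. That triangle contains $o$, so its edges subtend a total angle $2\pi$ there. The angle subtended by an edge increases with its length and decreases with $\rho$. The total never exceeds $2\pi$, and (14) follows.

Since $\theta_i\le2\arctan(\rho/r_i)$ and $\sum\theta_i=\pi$, for any $k>0$ we have
$$\tilde E\ge\pi k+\sum_i\min\left\{0,\ \delta_0r_i\rho-(r_i^2+2k)\arctan(\rho/r_i)\right\}.$$
The right side is nondecreasing in $\rho$ once $\delta_0\rho^2\ge(1-\delta_0)r_i^2+2k$ for all $i$. This condition holds in each row below, where the bound on $\rho$ comes from (14).

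| triangle | $\rho\ge$ | $k$ | $\tilde E\ge$ |
|---|---|---|---|
| $ccc$ | 0.2679 | 0.0065 | 0.0204 |
| $bcc$ | 0.28 | 0.0072 | 0.0185 |
| $bbc$ | 0.28 | 0.0072 | 0.0144 |
| $acc$, edge $cc$ long | 0.313 | 0.0092 | 0.0106 |
| $acc$, edge $ac$ long | 0.36 | 0.0122 | 0.0186 |
| $abc$ | 0.36 | 0.0122 | 0.0155 |
| $aac$ | 0.45 | 0.018 | 0.016 |
| $bbb$ | 0.37 | 0.003 | 0.009 |
| $abb$ | 0.43 | 0.016 | 0.030 |
| $aab$, $aaa$ | 0.53 | 0.004 | 0.012 |

**The ring $aaac$.** Let the indices 1, 2, 3 refer to an edge $ac$ in $aac$, an edge $ac$ in $acc$, and an edge $cc$ in $acc$. The derivative of (12) with respect to $l^2$ is at least $-1$. So $f_e\ge f_e'(0)\vartheta-\delta_0l_{ik}l_{jk}\vartheta^2/4$, which gives
$$f_1\ge(0.35-0.6\vartheta_1)\vartheta_1,\qquad f_2\ge(0.108-0.16\vartheta_2)\vartheta_2,\qquad f_3\ge(0.215-0.38\vartheta_3)\vartheta_3 .$$
Each $f_i$ is increasing. We must show that each edge at the disc gives it at least $0.14\min(\Lambda,0.07)$.

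The edge to the small neighbor gives $f_3$, with $\Lambda=\vartheta_3$. The edge to the middle large neighbor gives $2f_1$, with $\Lambda=2.5\vartheta_1$. Both cases follow at once.

Each of the other two edges gives $f_1+f_2-0.0096\vartheta_2$, with $\Lambda=1.25\vartheta_1+0.92\vartheta_2$. If $\vartheta_1\ge0.03$, then $f_1>0.0098$ suffices. Otherwise the formula for $d(l^2)/d\vartheta$ gives $1.08\vartheta_2\le l^2-s^2\le3.24\vartheta_1$, so $\vartheta_2\le3\vartheta_1$. The edge then gives at least $0.33\vartheta_1+0.084\vartheta_2\ge0.14\Lambda$.

## Appendix C. Second-order calculations

We compute at $\varepsilon=0$. The conclusions persist for small $\varepsilon$ by continuity.

Let a downward triangle have area $\Delta$ and sides $2L_i$, at distances $k_i$ from its circumcenter. Let $s_i$ be the circumradii of the adjacent upward triangles, and put $H_i=\sqrt{s_i^2-L_i^2}$. The small center lies at a distance $x_i=s_i-1+c_i-H_i$ inside side $i$. To second order, $c_i=L_i-1+x_i^2/(2L)$.

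The small disc is at distance $p_i=k_i-x_i-c_i$ from the circumcenter, along the outer unit normal $e_i$. If the central disc has center $v$ relative to the circumcenter, then to second order
$$G=p_i-v\cdot e_i+\frac{(v\cdot e_i^\perp)^2}{2m}.$$
Multiply by $L_i$ and sum, using $\sum L_ie_i=0$ and $\sum L_ik_i=\Delta$. With bars denoting means,
$$G\sum L_i=\Delta-\sum L_i(s_i-H_i+2L_i-3)-\sum x_i^2+\frac{\sqrt3}2\sum(p_i-\bar p)^2 \tag{15}$$
up to third order. To first order, $dG=d\bar s-(2+2/\sqrt3)\,d\bar L$. Since $ds=S/(3\sqrt3)$, this gives $\xi=2+3\sqrt3$.

Now take $(L_1,L_2,L_3)=(\bar L+mt,\ \bar L-mt,\ \bar L)$ with $\bar L=L+O(t^2)$. Then $\Delta=\sqrt3\bar L^2-2\sqrt3m^2t^2$ to second order. We use two periodic arrangements.

- **I.** The strips between lattice rows are sheared alternately to the left and right, so that all triangles are congruent. Then $s_i=\frac2{\sqrt3}\bar L(1+t^2/3)$ and $H_i=k_i$. To first order, $x_1=-x_2=2t$ and $dp_1=-dp_2=-4t$.
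- **II.** The downward triangles are congruent and the upward triangles are equilateral, as in the tiling of Napoleon's theorem. Then $s_i=2H_i=2L_i/\sqrt3$. To first order, $x_1=-x_2=2t/\sqrt3$ and $dp_1=-dp_2=-(2+2/\sqrt3)t$.

In both cases $x_3$ and $dp_3$ vanish to first order, and (15) becomes
$$G=3-2\bar L+\frac{Bt^2}{3L}.$$
So the solutions have $\bar L=L+Bt^2/(6L)$. Let $A_2$ and $D_2$ be the coefficients of $t^2$ in the area per large disc and in the covered area per large disc. We find:

| | $B$ | $A_2$ | $D_2/\pi$ |
|---|---|---|---|
| I | $12$ | $10.14\ldots$ | $7.44\ldots$ |
| II | $16/3+8/\sqrt3$ | $10.25\ldots$ | $5.61\ldots$ |

**The forms $Q_0$ and $Q_4$ are independent.** In both families, after a rigid motion, the period lattice changes only at second order. By Fourier expansion the first derivative is $u_h$ for a periodic $h$. The mean of $K$ vanishes on periodic displacements, and on linear maps it is a nonzero multiple of the trace. So averaging $\Psi=0$ shows that the mean of $\Psi''(u_h,u_h)$ is a fixed nonzero multiple of $A_2$. The mean of $W''(u_h,u_h)$ is $2(\delta_1A_2-D_2)$. A linear relation between $Q_0$ and $Q_4$ would therefore make the two vectors $(A_2,D_2)$ proportional. The table shows that they are not.

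**The forms $Q_1,Q_2,Q_3$ are nonzero.** Let $h$ be the indicator function of a row of upward triangles perpendicular to $n_j$. Then $u_h$ slides finitely many lattice rows along themselves. Add a displacement $t^2v$ of the rows in the direction $n_j$ that keeps all circumradii fixed. Take $v=0$ far out on the side where $\chi_j$ grows.

At fixed circumradius, the formulae of case I give $G-b=(2L/3+4/L)t^2=4t^2$. So in each strip, $Kv+\frac12\Psi''(u_h,u_h)$ is a positive multiple of the square of the shear. Multiply by $\chi_j$ and sum over one cell from each strip. Summation by parts shows that $Kv$ contributes zero. Hence $Q_j(h,f)\ne0$ when $f$ is the indicator function of one triangle of the row. Only finitely many values of $h$ enter this expression, so $h$ may be cut off to have finite support.
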